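# Dimension thresholds for chi-squared calibration of empirical likelihood and other minimum divergence tests

Claude

*Autonomous unpublished manuscript*

**Abstract.** Empirical likelihood and related minimum divergence methods test moment constraints by referring the cost of reweighting the sample to a chi-squared distribution. How fast the number of constraints $p$ may grow with the sample size $n$ has been an open question, and the best known sufficient rate is $p=o(n^{1/2})$. We determine the exact rate for every smooth divergence. We work in the range $p\le n^{1-\eta}$ with arbitrary $\eta>0$, under bounded standardized moments and without independence among coordinates. First, we show that chi-squared calibration of empirical likelihood is valid if and only if $p=o(n^{2/3})$. The same holds for exponential tilting. Second, we show that a general divergence has threshold $n^{(2\kappa-2)/(2\kappa-1)}$. The index $\kappa$ is computed from a one-dimensional objective function in which the rest of the sample enters as a Gaussian summary statistic. Third, we construct a divergence, unique up to its Taylor series, for which the unadjusted chi-squared calibration is valid throughout this range.

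## 1. Introduction

Empirical likelihood (EL) tests moment constraints by measuring how much the sample must be reweighted to satisfy them (Owen, 1990). Other divergences lead to exponential tilting (ET), entropy balancing and the generalized empirical likelihood family (Kitamura and Stutzer, 1997; Newey and Smith, 2004; Hainmueller, 2012). These methods share the Wilks phenomenon: for a fixed number $p$ of constraints, twice the minimized divergence is asymptotically chi-squared, so no variance needs to be estimated. In problems with many instruments or auxiliary summaries, however, $p$ cannot be regarded as fixed.

We ask how large $p$ can be before the Wilks phenomenon fails. Hjort et al. (2009) validated EL for $p=o(n^{1/3})$ with bounded components. Chen et al. (2009) reached $p=o(n^{1/2})$ under a linear factor model with sufficiently many moments. That rate has been regarded as likely to be the best possible, and to our knowledge it has not been improved; see also Liu et al. (2013) and Chang et al. (2015). Procedures for larger $p$ alter the statistic and its calibration (Lahiri and Mukhopadhyay, 2012; Cui et al., 2020). In parametric models, Portnoy (1988) obtained the rate $o(n^{2/3})$ for exponential families, and He et al. (2021) found exact thresholds for normal likelihood ratio tests. Recent work on debiasing (Lin et al., 2024; Chang and Kuchibhotla, 2026) enlarges the admissible dimension for estimating a scalar functional, but does not treat the likelihood ratio.

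Our approach uses an objective function resembling that of Sheng et al. (2026), who transported a mean to a population that releases only covariate summaries. Building on Zhang et al. (2020), they added the Gaussian log-likelihood of the summary to the divergence. They obtained its unreported covariance from the reweighted sample. A similar structure arises within a single sample: relative to one observation, the other $n-1$ observations act as an external study that reports one noisy number. The resulting augmented objective function is a Moreau envelope, an object also used in high-dimensional M-estimation (El Karoui et al., 2013; Bean et al., 2013).

We prove that two sequences of Taylor coefficients of this function determine the dimension threshold. For EL and ET, the threshold is $n^{2/3}$ for every distribution satisfying our moment condition. The coefficients can also be set to zero recursively. This produces a divergence whose statistic is asymptotically chi-squared, without any correction, whenever $p\le n^{1-\eta}$ for some $\eta>0$. The proof expands the statistic over trees and reduces its mean to a sum over cactus graphs. The dominance of cacti is familiar from random matrix theory (Cébron et al., 2016; Maillard et al., 2019). Here we establish it under moment bounds alone and exhibit an exact cancellation among the cacti.

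## 2. Notation and framework

Let $Z_1,\ldots,Z_n$ be independent and identically distributed (i.i.d.), with a distribution that may depend on $n$. Let $g(Z)\in\mathbb R^p$ be a moment function, and consider the null hypothesis $\operatorname{E}\{g(Z)\}=0$. All results are derived under this hypothesis. Let $\rho$ be a concave criterion that is smooth near zero, and write $\rho_d=\rho^{(d)}(0)$. We normalize $\rho_0=0$, $\rho_1=1$ and $\rho_2=-1$. The test statistic is

$$
W=2\sup_{\lambda\in\mathbb R^p}\sum_{i=1}^n\rho\{\lambda^\top g(Z_i)\}.
$$

By convex duality, the weights $w_i=\rho'\{\widehat\lambda^\top g(Z_i)\}$ at a smooth maximizer minimize $\sum_i\phi(w_i)$ subject to $\sum_i w_ig(Z_i)=0$, where $\phi(w)=\sup_t\{\rho(t)-wt\}$. The choice $\rho(t)=\log(1+t)$ gives the EL ratio statistic, and $\rho(t)=1-e^{-t}$ gives ET.

Let $\Sigma$ be the covariance matrix of $g(Z)$. Since $W$ is invariant under linear transformations of $g$, we work with $X_i=\Sigma^{-1/2}g(Z_i)$. Write $X$ for a generic copy and $\bar X$ for the sample mean. Fix $\alpha\in(0,1)$, and let $\chi^2_{p,1-\alpha}$ be the $(1-\alpha)$-quantile of $\chi^2_p$. We call the chi-squared calibration *exact* if $\Pr(W\le\chi^2_{p,1-\alpha})\to1-\alpha$.

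## 3. Chi-squared calibration with many constraints

To motivate the construction, remove the $i$th observation and let $\widehat\lambda_{-i}$ be the resulting multiplier. Near its maximum, the remaining objective function is approximately quadratic. Its curvature is the reweighted covariance matrix $H=-\sum_{j\ne i}\rho''(\widehat\lambda_{-i}^\top X_j)X_jX_j^\top$. Profiling subject to $\lambda^\top X_i=t$ gives $-(t-s)^2/(2h)$, where $s=\widehat\lambda_{-i}^\top X_i$ and $h=X_i^\top H^{-1}X_i$. This is the log-likelihood of a Gaussian summary $s$ with variance $h$. Restoring the observation leads to the augmented objective function

$$
M(h,s)=\max_t\left\{\rho(t)-\frac{(t-s)^2}{2h}\right\}. \tag{1}
$$

Near $(0,0)$, we have $M=\rho(t)-h\rho'(t)^2/2$, where $t$ solves $t=s+h\rho'(t)$. Thus $M$ extends smoothly to $h=0$.

The observation increases $W$ by about $2M(h,s)$ and receives the weight $\partial_sM(h,s)$. If $s\sim N(0,h)$, it is natural to require that the increase have mean zero and the weight have mean one, whatever the value of $h$. This reasoning is only a motivation, and the proofs do not rely on it. Let $\mathcal D=2\partial_h+\partial_s^2$ and define

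$$
a_j=\frac{\mathcal D^jM(0,0)}{2^jj!},\qquad b_j=\frac{\mathcal D^j\partial_sM(0,0)}{2^jj!}. \tag{2}
$$

These are the coefficients of $h^j$ when the Taylor series of $M$ and $\partial_sM$ are averaged termwise over $s\sim N(0,h)$. Direct calculation gives

$$
a_0=a_1=0,\qquad b_0=1,\qquad b_1=\rho_3/2-1,\qquad a_2=\rho_3/2+\rho_4/8. \tag{3}
$$

Define the *index* of $\rho$ by

$$
\kappa=\min\big(\{j:a_j\neq0\}\cup\{2j:j\ge1,\ b_j\ne0\}\big)\in\{2,3,\ldots,\infty\}.
$$

Theorem 1 describes the large-sample behavior of $W$. Its proof occupies Sections 2–5 of the supplementary materials.

**Theorem 1.** *Assume conditions (C1)–(C3) in Section 1 of the supplementary materials. For every integer $r$ with $2\le r\le\kappa$,*

$$
W=n\|\bar X\|^2+\frac{B_r}{n^{r-1}}+O_p\left\{1+\frac p{n^{1/2}}+\Big(\frac pn\Big)^{1/2}\frac{p^r}{n^{r-1}}\right\},
$$

*where*

$$
B_r=2a_r\operatorname{E}\|X\|^{2r}+b_{r/2}^2\,\big\|\operatorname{E}(\|X\|^rX)\big\|^2
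$$

*and the second term is omitted for odd $r$. Moreover, $(n\|\bar X\|^2-p)/(2p)^{1/2}$ converges in distribution to $N(0,1)$.*

The conditions require that $p\to\infty$, that $p\le n^{1-\eta}$ for some $\eta>0$, and that each moment of $u^\top X$ be bounded uniformly over unit vectors $u$. The moment condition holds for linear factor models with independent factors having bounded moments. It also holds for sub-Gaussian and log-concave vectors, whose coordinates may be dependent. Comparing the shift $B_\kappa/n^{\kappa-1}$ with the standard deviation $(2p)^{1/2}$ yields the threshold.

**Theorem 2.** *Assume (C2) and (C3), and let $\kappa<\infty$. The chi-squared calibration is exact for all sequences of distributions satisfying (C1) if and only if*

$$
p=o\big\{n^{(2\kappa-2)/(2\kappa-1)}\big\}. \tag{4}
$$

*If $a_\kappa>0$, then (4) is necessary for each individual sequence satisfying (C1). In that case, the Type I error rate tends to one whenever $p/n^{(2\kappa-2)/(2\kappa-1)}\to\infty$.*

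For EL, (3) gives $a_2=1/4$, and for ET it gives $a_2=3/8$. Hence each is exact if and only if $p=o(n^{2/3})$. At the boundary, suppose that $p/n^{2/3}\to c$ and $\operatorname{E}\|X\|^4/p^2\to\mu$. Theorem 1 shows that the coverage probability of EL converges to

$$
\Phi\big(z_{1-\alpha}-\mu c^{3/2}/\sqrt8\big),
$$

where $\Phi$ is the standard normal distribution function and $z_{1-\alpha}=\Phi^{-1}(1-\alpha)$.

The entropy statistic with weights normalized to sum to one equals $-2n\log\{1-W_{\rm ET}/(2n)\}$. Normalization therefore adds $p^2/(4n)\{1+o_p(1)\}$ to the shift and leaves the threshold unchanged.

## 4. Calibration in higher dimensions via the choice of divergence

The threshold $n^{2/3}$ is a property of the classical criteria, and it can be raised by changing $\rho$. The equation $b_j=0$ determines $\rho_{2j+1}$ from the lower derivatives, and $a_j=0$ determines $\rho_{2j}$. Solving these equations in turn gives a unique sequence $(\rho_d^*)_{d\ge3}$, which begins

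$$
\rho_3^*=2,\qquad \rho_4^*=-8,\qquad \rho_5^*=40,\qquad \rho_6^*=-280.
$$

Theorem 3 shows that this sequence characterizes the Wilks phenomenon in nearly linear dimension. It is proved in Section 5 of the supplementary materials.

**Theorem 3.** *There is a criterion $\rho^*$ satisfying (C3) with derivatives $(\rho_d^*)_{d\ge3}$. A criterion satisfying (C3) has an exact chi-squared calibration for all sequences satisfying (C1) and (C2) if and only if $\rho_d=\rho_d^*$ for every $d\ge3$. If this equality holds for $3\le d\le2r-2$, then $\kappa\ge r$.*

The exponent one cannot be exceeded. For Gaussian data with $p\ge n$, the vectors $X_i$ are linearly independent, so $W=2n\sup_t\rho(t)$ is not random. Finitely many derivatives already give a substantial improvement. For example, the concave polynomial

$$
\rho(t)=t-\frac{t^2}2+\frac{t^3}3-\frac{t^4}3+\frac{t^5}3-\frac{7t^6}{18}
$$

has $\kappa\ge4$ and is exact for $p=o(n^{6/7})$.

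In model checking, the moment function $g(Z,\theta)$ involves a parameter $\theta$ of fixed dimension, and the constraints hold at $\theta_0$. Let $W(\theta)$ be the corresponding statistic. Theorem 4, proved in Section 6 of the supplementary materials, shows that estimating $\theta_0$ does not move the thresholds.

**Theorem 4.** *Assume (C1)–(C4) with $g(Z)=g(Z,\theta_0)$. If $\widehat\theta-\theta_0=O_p(n^{-1/2})$, then $W(\widehat\theta)=W(\theta_0)+O_p(1+p/n^{1/2})$. In particular, the expansion in Theorem 1 and the conclusions on coverage derived from it hold for $W(\widehat\theta)$.*

## 5. Comparison between the classical criteria and the proposed criteria

Table 1 lists the leading shifts and thresholds, with $m_k=\operatorname{E}\|X\|^k$ and $v=\|\operatorname{E}(\|X\|^2X)\|^2$.

**Table 1.** Thresholds for validity over all distributions satisfying (C1)

| Criterion | $\rho(t)$ | $\kappa$ | Leading shift | Threshold |
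|---|---|---|---|---|
| EL | $\log(1+t)$ | 2 | $m_4/(2n)$ | $n^{2/3}$ |
| ET | $1-e^{-t}$ | 2 | $(3m_4+v)/(4n)$ | $n^{2/3}$ |
| Continuous updating | $t-t^2/2$ | 2 | $v/n$ | $n^{2/3}$ |
| Proposed, index 3 | $3t/2-(1+2t)\log(1+2t)/4$ | 3 | $-7m_6/(3n^2)$ | $n^{4/5}$ |
| Proposed, infinite index | $\rho^*(t)$ | $\infty$ | none | every $n^{1-\eta}$ is allowed |

No member of the Cressie–Read family improves on EL. For this family, $\rho'(t)=(1+\gamma t)^{-1/\gamma}$ near zero, and (3) gives

$$
a_2=(1+\gamma)(3-2\gamma)/8,\qquad b_1=(\gamma-1)/2.
$$

These never vanish together, so $\kappa=2$ for every $\gamma$. Continuous updating has $a_2=0$ but $b_1\neq0$, so it fails when $\|X\|^2$ is appreciably correlated with a linear combination of $X$. EL has $b_1=0$ but $a_2\neq0$. The proposed criteria remove both terms.

The shift for EL agrees with the Bartlett factor of DiCiccio et al. (1991). For fixed $p$, the term of order $n^{-1}$ in the mean of $W$ has coefficient $m_4/2-\operatorname{E}(X_1^\top X_2)^3/3$. Its skewness part cannot be removed by changing $\rho_4$. Under (C1), however, that part is $O(p^{3/2})$, and so it shifts $W$ by only $o(p^{1/2})$. This explains why one criterion can serve all distributions when $p$ is large.

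## 6. Discussion

We have determined the dimension threshold of the Wilks phenomenon for every smooth criterion, and identified the criteria for which no power of $n$ below one is a barrier. The results are asymptotic and concern the null distribution. We have not studied power or finite-sample accuracy.

For given $r$ and $\eta$, the proofs use finitely many moments, but we have not minimized their number. Condition (C1) excludes strongly localized moment functions, such as indicators of many small cells. Theorem 4 assumes a root-$n$ consistent estimator and does not show that the minimizer of $W(\theta)$ is one. Finally, we do not know whether the Taylor series of $\rho^*$ converges, or whether some criterion remains exact for all $p=o(n)$.

## Supplementary materials

### 1. Conditions

**(C1)** The vector $g(Z)$ has mean zero and a nonsingular covariance matrix. For every $q\ge2$, there is a constant $K_q$, independent of $n$, such that $\operatorname{E}|u^\top X|^q\le K_q\|u\|^q$ for all $u\in\mathbb R^p$.

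**(C2)** As $n\to\infty$, we have $p\to\infty$ and $p\le n^{1-\eta}$ for some fixed $\eta>0$.

**(C3)** The function $\rho:\mathbb R\to[-\infty,\infty)$ is concave and infinitely differentiable near zero, with $(\rho_0,\rho_1,\rho_2)=(0,1,-1)$.

**(C4)** Let $X_i(\theta)=\Sigma^{-1/2}g(Z_i,\theta)$. There are functions $D_{ij}=D_j(Z_i)\in\mathbb R^p$ and $R_i=R(Z_i)$ such that, in a fixed neighborhood of $\theta_0$,

$$
\Big\|X_i(\theta)-X_i-\sum_j(\theta_j-\theta_{0j})D_{ij}\Big\|\le R_i\|\theta-\theta_0\|^2.
$$

Each $D_{ij}$ satisfies the moment bounds in (C1), and $\operatorname{E}R_i^2=O(p)$.

Throughout, $\delta=(p/n)^{1/2}$, matrix norms are operator norms, and $C$ denotes constants independent of $n$ and $p$. Condition (C1) implies $\operatorname{E}\|X\|^q\le K_qp^{q/2}$. Together with (C2), this gives $\max_i\|X_i\|=o_p(n^{1/2})$.

Tropp (2016, Theorem I) shows that independent centered symmetric $p\times p$ matrices $Y_i$ satisfy

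$$
\operatorname{E}\Big\|\sum_iY_i\Big\|\le C\Big\{\log(2p)\Big\|\sum_i\operatorname{E}Y_i^2\Big\|\Big\}^{1/2}+C\log(2p)\big(\operatorname{E}\max_i\|Y_i\|^2\big)^{1/2}.
$$

Take $Y_i=(X_iX_i^\top-I)/n$. Then $\|\sum_i\operatorname{E}Y_i^2\|\le Cp/n$, and $(\operatorname{E}\max_i\|Y_i\|^2)^{1/2}=O(pn^{1/q-1})$ for every $q$. Hence $S=n^{-1}\sum_iX_iX_i^\top$ satisfies $\|S-I\|=o_p(1)$. The same argument gives $\|n^{-1}\sum_iD_{ij}D_{ij}^\top\|=O_p(1)$ under (C4).

### 2. Moment bounds for graphs and trees

Graphs are finite and connected, and may have loops and multiple edges. Each edge consists of two half-edges, and automorphisms act on half-edges. For a graph $G=(V,\mathcal E)$, let $c(G)=|\mathcal E|-|V|+1$. A *cactus* is a graph in which each edge lies on at most one cycle; it has exactly $c(G)$ cycles. Attach independent copies $X_y$ of $X$ to the vertices $y$, and put

$$
\operatorname{val}(G)=\operatorname{E}\prod_{yz\in\mathcal E}X_y^\top X_z.
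$$

**Lemma 1.** *We have $|\operatorname{val}(G)|\le Cp^{c(G)}$. If $G$ is not a cactus, then $|\operatorname{val}(G)|\le Cp^{c(G)-1/2}$.*

*Proof.* Let $f(X)=\prod_j(u_j^\top X)$ for fixed vectors $u_j$. By Hölder's inequality and (C1), each of $\operatorname{E}f(X)$, $\operatorname{E}\{f(X)X\}$ and $\operatorname{E}\{f(X)XX^\top\}$ has norm at most $C\prod_j\|u_j\|$.

Choose a connected spanning subgraph $G_0$. For each edge $yz$ outside $G_0$, write $X_y^\top X_z=\operatorname{E}_\xi(\xi^\top X_y)(\xi^\top X_z)$ with an independent vector $\xi$ of random signs. Conditionally on these vectors, each such edge supplies two fixed vectors of norm $p^{1/2}$. If $G_0$ is a spanning tree, integrating out its leaves one at a time gives the first bound.

If $G$ is not a cactus, it contains two vertices $y,z$ joined by three internally disjoint paths. Let $G_0$ consist of these paths with trees attached, so that $c(G)-2$ edges lie outside $G_0$. Integrate out the attached trees and then the interior vertices of the paths. What remains is

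$$
\operatorname{E}\Big\{f_1(X_y)f_2(X_z)\prod_{j=1}^3X_y^\top A_jX_z\Big\},
$$

where $f_1$ and $f_2$ are products of linear forms. The product of the norms of their vectors and of the matrices $A_j$ is at most $Cp^{c(G)-2}$. Since $\operatorname{E}|X_y^\top AX_z|^q\le K_q^2\|A\|^qp^{q/2}$, Hölder's inequality gives the bound $Cp^{c(G)-2}p^{3/2}$. ∎

Let $Q_2(x)=xx^\top-I$, and let $Q_d(x)=x^{\otimes d}$ for $d\ne2$. For a tree $T$ with at least one edge, place the tensor $n^{-1}\sum_iQ_d(X_i)$ at each vertex of degree $d$. Contracting along the edges gives a statistic $\langle T\rangle$.

Call a vertex *centered* if its degree is one or two, since its tensor then has mean zero. Let $w(T)$ be the number of centered vertices, called the *weight* of $T$. There are finitely many trees of each weight.

A partition $\pi$ of the vertices is *admissible* if no centered vertex forms a block by itself. Let $T/\pi$ be the graph obtained by identifying the vertices in each block. Then

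$$
c(T/\pi)=\sum_{b\in\pi}(|b|-1)\ge w(T)/2\quad\text{for admissible }\pi. \tag{S1}
$$

**Lemma 2.** *For a tree $T$ of weight $w$,*

$$
\operatorname{E}\langle T\rangle=\sum_{\pi\ \mathrm{admissible}}n^{-c(T/\pi)}\operatorname{val}(T/\pi)+O(n^{-1}).
$$

*Moreover, $|\operatorname{E}\langle T\rangle|\le C\delta^w$ and $\operatorname{var}\langle T\rangle\le C\delta^{2w-2}/n$. In particular, $\langle T\rangle=O_p(\delta^w)$.*

*Proof.* Expand $\langle T\rangle$ over assignments of sample indices to vertices, and group the assignments by the partition $\pi$ they induce. With $c=c(T/\pi)$, those inducing $\pi$ carry the total factor $n^{-c}\{1+O(n^{-1})\}$. Their expectation is zero unless $\pi$ is admissible.

For admissible $\pi$, expand each $Q_2$. Choosing $xx^\top$ everywhere gives $\operatorname{val}(T/\pi)$. Choosing $-I$ at some vertices suppresses those vertices, merging the two edges at each. This lowers $\sum_b(|b|-1)$ by at least one, so the term is $O(p^{c-1})$ by Lemma 1. Both claims about the mean now follow from (S1).

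Only pairs of assignments that share an index contribute to the variance. Let $\pi$ be the induced partition of two copies of $T$, and put $j=\sum_{b\in\pi}(|b|-1)$. These pairs carry a total factor of at most $n^{-j}$.

The expectation of the product vanishes unless $\pi$ is admissible, in which case $j\ge w$. The quotient is connected and has $c=j-1$. Any suppression lowers $j$ by at least one and leaves at most two components, whose values of $c$ sum to at most $j-1$. The contribution is therefore $O(n^{-j}p^{j-1})=O(\delta^{2w-2}/n)$.

The product of the two separate expectations is either zero or $O(p^{c_1+c_2})$, where $w\le c_1+c_2\le j-1$. It contributes $O(\delta^{2w}/n)$. ∎

A *rooted tree* has one additional open half-edge, which is counted in the degree. Its contraction is a vector. The inner product of two such vectors is the statistic of the tree obtained by joining their open half-edges. Thus a rooted tree of weight $w$ has norm $O_p(\delta^w)$.

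### 3. Tree expansion of the statistic

We use two classical counting facts. First, by the orbit–stabilizer theorem, summing over isomorphism classes of graphs with $e$ edges, with weights $1/|\operatorname{Aut}G|$, is equivalent to the following operation. Sum over the ways of grouping the half-edges of $e$ labeled, oriented edges into vertices, and divide by $2^ee!$.

Second, suppose that $\lambda=\nabla\Psi(\lambda)$ is solved recursively as a formal series. Then

$$
\Psi(\lambda)-\frac{\|\lambda\|^2}2=\sum_T\frac{\Psi_T}{|\operatorname{Aut}T|}, \tag{S2}
$$

where $\Psi_T$ contracts the tensors $\nabla^{\deg y}\Psi(0)$ along the tree $T$. Indeed, repeated substitution expresses $\lambda$ as the corresponding sum over rooted trees (see Bass et al., 1982). Consequently, $\Psi(\lambda)$ counts each tree once per vertex, and $\|\lambda\|^2/2$ counts it once per edge. These counts differ by one.

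Apply (S2) in dimension one with $\Psi(\lambda)=\rho(s+h^{1/2}\lambda)$. The left side is the Taylor series of (1) in $h$. Each derivative in $s$ adds a labeled half-edge to some vertex. Hence

$$
(2\partial_h)^j\partial_s^mM(0,0)=\sum_\sigma\prod_{b\in\sigma}\rho_{|b|}. \tag{S3}
$$

Here $\sigma$ ranges over partitions of $j$ pairs of half-edges and $m$ further half-edges such that the $j$ pairs, viewed as edges, form a tree on the parts.

**Lemma 3.** *Let $x_1,\ldots,x_n$ be random vectors with $\max_i\|x_i\|=o_p(n^{1/2})$ and $\|n^{-1}\sum_ix_ix_i^\top-I\|=o_p(1)$. Put $L(\lambda)=n^{-1}\sum_i\rho(\lambda^\top x_i)$. Suppose that $\max_i|\lambda_0^\top x_i|=o_p(1)$ and that $\zeta=\|\nabla L(\lambda_0)\|=O_p(n^{-1/2})$. With probability tending to one, $L$ has a maximizer $\widehat\lambda$ satisfying $\|\widehat\lambda-\lambda_0\|\le4\zeta$ and $L(\widehat\lambda)-L(\lambda_0)\le\zeta^2$.*

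*Proof.* On the ball of radius $5\zeta$ around $\lambda_0$, all $\lambda^\top x_i$ are uniformly $o_p(1)$. Thus $\nabla^2L\preceq-I/2$ there with probability tending to one. On this ball,

$$
L(\lambda)\le L(\lambda_0)+\zeta\|\lambda-\lambda_0\|-\|\lambda-\lambda_0\|^2/4.
$$

Both claims follow from this bound and the concavity of $L$. ∎

Write $\rho_T=\prod_y\rho_{\deg y}$ for the product over the vertices of $T$.

**Lemma 4.** *For every integer $r\ge1$,*

$$
W=2n\sum_{T:\,w(T)\le2r}\frac{\rho_T\langle T\rangle}{|\operatorname{Aut}T|}+O_p(1+n\delta^{2r+1}).
$$

*Moreover, the maximizer satisfies $\max_i|\widehat\lambda^\top X_i|=o_p(1)$ and $\|\widehat\lambda-\bar X\|=O_p(\delta^2)$.*

*Proof.* Fix an integer $N\ge\max(2r,1/\eta)$, so that $\delta^N\le n^{-1/2}$. Define

$$
\Psi_\epsilon(\lambda)=\epsilon\bar X^\top\lambda-\frac\epsilon2\lambda^\top(S-I)\lambda+\sum_{d=3}^N\frac{\rho_d}{d!\,n}\sum_i(\lambda^\top X_i)^d.
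$$

Let $L(\lambda)=n^{-1}\sum_i\rho(\lambda^\top X_i)$. Then $L_N(\lambda)=\Psi_1(\lambda)-\|\lambda\|^2/2$ is $L$ with $\rho$ replaced by its Taylor polynomial of degree $N$.

The equation $\lambda=\nabla\Psi_\epsilon(\lambda)$ has a formal solution $\sum_{k\ge1}\epsilon^k\lambda_k$. Here $\lambda_1=\bar X$, and $\lambda_k$ is a fixed linear combination of rooted trees of weight $k$. Truncate this series after $\epsilon^N$, and substitute it into $\Psi_\epsilon(\lambda)-\|\lambda\|^2/2$ and into the gradient of that function.

Both results are polynomials in $\epsilon$. Their coefficients of $\epsilon^k$ are fixed linear combinations of trees and of rooted trees, respectively, of weight $k$. Through order $N$, the first polynomial agrees with (S2) and the second vanishes. Set $\epsilon=1$ and $\lambda_0=\sum_{k=1}^N\lambda_k$. Lemma 2 gives

$$
L_N(\lambda_0)=\sum_{w(T)\le2r}\frac{\rho_T\langle T\rangle}{|\operatorname{Aut}T|}+O_p(\delta^{2r+1}),\qquad \|\nabla L_N(\lambda_0)\|=O_p(\delta^{N+1}).
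$$

Let $t_i=\lambda_0^\top X_i$. For an integer $q\ge2$, the average $n^{-1}\sum_it_i^{2q}$ is a fixed linear combination of trees of weight at least $2q$. It is therefore $O_p(\delta^{2q})$. Taking $q$ large gives $\max_i|t_i|=O_p(n^{1/(2q)}\delta)=o_p(1)$.

Taylor's theorem now yields $L(\lambda_0)-L_N(\lambda_0)=O_p(\delta^{N+1})$ and

$$
\|\nabla L(\lambda_0)-\nabla L_N(\lambda_0)\|\le C\|S\|^{1/2}\Big(n^{-1}\sum_it_i^{2N}\Big)^{1/2}=O_p(\delta^N),
$$

where the inequality holds with probability tending to one. Lemma 3 completes the proof. ∎

### 4. Cancellation among cacti

**Lemma 5.** *If $2\le r\le\kappa$, then*

$$
2n\sum_{w(T)\le2r}\frac{\rho_T\operatorname{E}\langle T\rangle}{|\operatorname{Aut}T|}=p+\frac{B_r}{n^{r-1}}+O\big(1+p^{1/2}\delta^2+n\delta^{2r+2}\big).
$$

*Proof. Step 1: reduction to cacti.* Insert the expansion in Lemma 2. By Lemma 1, quotients with $c>r$ contribute $O(n\delta^{2r+2})$. Quotients that are not cacti have $c\ge2$ and contribute $O(n\delta^4p^{-1/2})=O(p^{1/2}\delta^2)$. By (S1), every admissible pair $(T,\pi)$ with $c\le r$ has $w(T)\le2r$, so none of these pairs is lost by truncation.

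A *splitting* of a graph $G$ divides the half-edges at each vertex into parts, each becoming a new vertex, so that the result is a tree. Once the edges are labeled and oriented, a pair $(T,\pi)$ is the same as a graph $G=T/\pi$ together with a splitting. It is admissible exactly when $G$ has no vertex of degree one and each vertex of degree two is split. It remains to evaluate

$$
2n\sum_{\substack{G\ \mathrm{cactus}\\c(G)\le r}}\frac{n^{-c(G)}\operatorname{val}(G)}{|\operatorname{Aut}G|}\sum_{\text{admissible splittings}}\rho_T. \tag{S4}
$$

*Step 2: splittings of a cactus.* We claim that splittings correspond bijectively to the following data:

1. for each cycle, one of its vertices, called its *owner*;
2. for each vertex $y$, a partition of its half-edges such that the pairs belonging to cycles owned by $y$ form a tree on the parts.

Given a splitting, delete the edges of a cycle of length $\ell$. This separates $G$ into $\ell$ components and the tree into $\ell+1$ components. Each component of the tree contains an endpoint of a deleted edge. Hence there is exactly one vertex of the cycle whose two half-edges on the cycle end up in different components. Declare it the owner.

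Now fix $y$. Since $G$ is a cactus, two half-edges at $y$ are joined by a path in the tree that avoids the parts of $y$ exactly when they belong to a cycle owned by $y$. The connectedness and acyclicity of the tree therefore give property 2.

Conversely, take data as above, and let $j_y$ be the number of cycles owned by $y$. The split graph has $\sum_y(1+j_y)=|\mathcal E|+1$ vertices, so it is a tree if it is connected. Draw an arrow $z\to y$ when $y\ne z$ owns a cycle through $z$. Consecutive arrows use different cycles. As the incidence graph of vertices and cycles is a forest, the arrows contain no directed cycle.

By induction along the arrows, the parts of $y$ are connected to each other using only cycles owned by $y$ or by its predecessors. The split graph is thus connected. This connection avoids every cycle through $y$ that $y$ does not own, so the owners recovered from the splitting are the prescribed ones. The claim follows.

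For fixed owners, (S3) shows that the sum of $\rho_T$ factors over vertices. The factor at $y$ is

$$
(2\partial_h)^{j_y}\partial_s^{\deg y-2j_y}M(0,0).
$$

*Step 3: vertices of degree two.* Such a vertex is split exactly when it owns a cycle, and its factor is then $\rho_1^2=1$. In particular, each cycle contains at most one of them. The graph consisting of a single loop has value $p$ and two automorphisms, so it contributes $p$ to (S4).

For every other graph, suppress the vertices of degree two. This gives a cactus $G'$ of minimum degree at least three. It has the same $c$, and the same value because $\operatorname{E}XX^\top=I$. The original graph is obtained from $G'$ by subdividing at most one edge of each cycle. Its automorphism group is the stabilizer of this choice in $\operatorname{Aut}G'$. We may therefore sum over $G'$, with weight $1/|\operatorname{Aut}G'|$, and over all such choices.

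Give each vertex $y$ of $G'$ its own variables $(h_y,s_y)$. A cycle $\mathcal C$ of length $\ell$ is owned either by one of its $\ell$ vertices or by a new vertex on one of its $\ell$ edges. It thus acts on $\prod_yM(h_y,s_y)$ by the operator

$$
\sum_{y\in\mathcal C}2\partial_{h_y}\prod_{z\in\mathcal C\setminus\{y\}}\partial_{s_z}^2+\ell\prod_{z\in\mathcal C}\partial_{s_z}^2=\sum_{y\in\mathcal C}\mathcal D_y\prod_{z\in\mathcal C\setminus\{y\}}\partial_{s_z}^2.
$$

Each end of a bridge contributes one derivative in $s$. Consequently, the coefficient of $2n^{1-c(G')}\operatorname{val}(G')/|\operatorname{Aut}G'|$ in (S4) is

$$
\sum_{\text{owners in }G'}\ \prod_y\mathcal D^{j_y}\partial_s^{\deg y-2j_y}M(0,0). \tag{S5}
$$

*Step 4: vanishing factors.* Fix a nonzero term of (S5), and delete the bridges of $G'$. In each resulting component, following the arrows from Step 2 ends at a vertex that owns every cycle through it. Call such a vertex a *sink*.

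Suppose first that $G'$ has no bridge. By (2), the factor at a sink $y$ is a multiple of $a_{j_y}$. Therefore $j_y\ge\kappa\ge r$. Since $c(G')\le r$, the sink owns all the cycles, and there are exactly $r$. Any other vertex would have degree two. Hence $G'$ is a single vertex with $r$ loops. Its value is $\operatorname{E}\|X\|^{2r}$, it has $2^rr!$ automorphisms, and (S5) equals $2^rr!\,a_r$. Its contribution is $2a_r\operatorname{E}\|X\|^{2r}/n^{r-1}$.

Suppose next that $G'$ has a bridge. At least two components then meet exactly one bridge. A sink $y$ in such a component has $j_y\ge1$, because its degree is at least three. If the sink does not meet the bridge, its factor is a multiple of $a_{j_y}$, which forces $j_y\ge r$. If it does, its factor is a multiple of $b_{j_y}$, which forces $j_y\ge r/2$.

Since $c(G')\le r$, there are exactly two such components. Their sinks each meet a bridge and own $r/2$ cycles, and there are no other cycles. The minimum degree condition forces these cycles to be loops and the two sinks to be joined by a single edge. This graph has value $\|\operatorname{E}(\|X\|^rX)\|^2$. With $j=r/2$, it has $2(2^jj!)^2$ automorphisms, and (S5) equals $(2^jj!\,b_j)^2$. Its contribution is $b_{r/2}^2\|\operatorname{E}(\|X\|^rX)\|^2/n^{r-1}$.

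Adding the three contributions proves the lemma. ∎

### 5. Proofs of Theorems 1–3

*Proof of Theorem 1.* The only tree of weight two is a single edge. Its term in Lemma 4 is $n\|\bar X\|^2$, which has mean $p$. For every other tree, Lemma 2 gives $\operatorname{var}(n\langle T\rangle)\le Cn\delta^4=Cp^2/n$. Replacing these terms by their means and applying Lemma 5 proves the expansion.

Next, write

$$
n\|\bar X\|^2=n^{-1}\sum_i\|X_i\|^2+2n^{-1}\sum_{i<j}X_i^\top X_j.
$$

The first term is $p+O_p(p/n^{1/2})$. For the second, we use Theorem 1 of Hall (1984). For a symmetric degenerate kernel $k_n$, put $\widetilde k_n(x,y)=\operatorname{E}\{k_n(X,x)k_n(X,y)\}$. That theorem states that $\sum_{i<j}k_n(X_i,X_j)$ is asymptotically normal, with mean zero and variance $n^2\operatorname{E}k_n^2/2$, provided

$$
(\operatorname{E}\widetilde k_n^2+n^{-1}\operatorname{E}k_n^4)/(\operatorname{E}k_n^2)^2\to0.
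$$

For $k_n(x,y)=x^\top y$, we have $\widetilde k_n=k_n$, $\operatorname{E}k_n^2=p$ and $\operatorname{E}k_n^4\le Cp^2$. The condition holds, and the limiting distribution follows. ∎

*Proof of Theorem 2.* Put $\tau_n=p^{\kappa-1/2}/n^{\kappa-1}$, so that (4) is equivalent to $\tau_n\to0$. Theorem 1 with $r=\kappa$ gives

$$
\frac{W-p}{(2p)^{1/2}}=\xi_n+\frac{B_\kappa}{\sqrt2\,p^\kappa}\,\tau_n+o_p(\tau_n),
$$

where $\xi_n$ converges in distribution to $N(0,1)$. Also, $(\chi^2_{p,1-\alpha}-p)/(2p)^{1/2}\to z_{1-\alpha}$. Since $|B_\kappa|\le Cp^\kappa$, condition (4) is sufficient.

If (4) fails, then $\tau_n$ is bounded away from zero along a subsequence. The calibration is then not exact for any sequence of distributions for which $B_\kappa/p^\kappa$ has constant sign and is bounded away from zero. We verify this in three cases.

If $a_\kappa>0$, Jensen's inequality gives $B_\kappa\ge2a_\kappa p^\kappa$ for every distribution. This also proves the last two assertions of the theorem.

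If $a_\kappa<0$, take $X$ standard normal. Then $B_\kappa\le2a_\kappa p^\kappa$.

If $a_\kappa=0$, then $\kappa$ is even and $b_{\kappa/2}\ne0$. Take $X=(\xi,(1+\xi/2)^{1/2}U^\top)^\top$, where $\xi$ is a random sign independent of $U\sim N(0,I_{p-1})$. This vector satisfies (C1), and

$$
p^{-\kappa/2}\operatorname{E}(\|X\|^\kappa\xi)\to\{(3/2)^{\kappa/2}-(1/2)^{\kappa/2}\}/2>0.
$$

Thus $B_\kappa/p^\kappa$ is positive and bounded away from zero. ∎

*Proof of Theorem 3.* In (S3), the partition has a single part when $j=0$ and at least two parts otherwise. Expanding $\mathcal D^j$ therefore shows that $2^jj!\,a_j$ equals $\rho_{2j}$ plus a polynomial in the lower derivatives. Likewise, $2^jj!\,b_j$ equals $\rho_{2j+1}$ plus such a polynomial.

The equations $b_1=a_2=b_2=a_3=\cdots=0$ thus have a unique solution, and $\kappa=\infty$ exactly for this solution. Matching it through order $2r-2$ gives $a_j=0$ for $j<r$ and $b_j=0$ for $1\le j\le r-2$. Hence $\kappa\ge r$.

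By Borel's theorem, some smooth function has the prescribed derivatives at zero. It is concave on a small interval around zero, and any concave extension from that interval satisfies (C3).

If $\kappa=\infty$, choose $r$ with $(2r-2)/(2r-1)>1-\eta$. Then $B_r=0$ and the remainder in Theorem 1 is $o_p(p^{1/2})$, so the calibration is exact. If $\kappa<\infty$, Theorem 2 gives a sequence satisfying (C1) and (C2) for which it is not. ∎

For the numerical values, put $f=\rho'$. The expansion of (1) begins

$$
M(h,s)=\rho+\frac h2f^2+\frac{h^2}6(f^3)'+\frac{h^3}{24}(f^4)''+\cdots,
$$

with the functions evaluated at $s$. This gives (3). When $(\rho_3,\rho_4)=(2,-8)$, it also gives

$$
b_2=\rho_5/8-5,\qquad a_3=\rho_6/48+\rho_5/8+5/6.
$$

Setting these to zero yields $\rho_5^*=40$ and $\rho_6^*=-280$. The criterion of index 3 in Table 1 has $(\rho_3,\ldots,\rho_6)=(2,-8,48,-384)$, so $a_3=-7/6$. The polynomial in Section 4 of the main text is concave because

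$$
-\rho''(t)=(1-t)^2+t^2(3-20t/3+35t^2/3)>0.
$$

### 6. Proof of Theorem 4

Let $\Delta_i=X_i(\widehat\theta)-X_i$. Condition (C4) and the matrix bounds in Section 1 above give $\|\sum_i\Delta_i\Delta_i^\top\|=O_p(1)$. Hence the vectors $x_i=X_i+\Delta_i$ satisfy the first two assumptions of Lemma 3.

Let $\widehat\lambda$ be the maximizer at $\theta_0$, and put $t_i=\widehat\lambda^\top X_i$ and $e_i=\widehat\lambda^\top\Delta_i$. By Lemma 4,

$$
\max_i|t_i|=o_p(1),\qquad \sum_it_i^2=O_p(p),\qquad \sum_ie_i^2=O_p(\delta^2).
$$

Taylor's theorem and the Cauchy–Schwarz inequality then give

$$
\sum_i\{\rho(t_i+e_i)-\rho(t_i)\}=\sum_ie_i+O_p(\delta p^{1/2}).
$$

Let $\bar D_j=n^{-1}\sum_iD_{ij}$. We have $\|\operatorname{E}D_{ij}\|\le C$ and $\|\bar D_j-\operatorname{E}D_{ij}\|=O_p(\delta)$. Together with $\|\widehat\lambda-\bar X\|=O_p(\delta^2)$, these imply

$$
\widehat\lambda^\top\bar D_j=\bar X^\top\operatorname{E}D_{1j}+O_p(\delta^2)=O_p(n^{-1/2}+\delta^2).
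$$

It follows from (C4) that $\sum_ie_i=O_p(1+\delta p^{1/2})$.

Finally, since $\sum_i\rho'(t_i)X_i=0$, the gradient of the perturbed objective function at $\widehat\lambda$ is

$$
n^{-1}\sum_i\rho'(t_i+e_i)\Delta_i+n^{-1}\sum_i\{\rho'(t_i+e_i)-\rho'(t_i)\}X_i.
$$

Its norm is $O_p(n^{-1/2})$. By Lemma 3, maximizing again changes the statistic by $O_p(1)$. Since $\delta p^{1/2}=p/n^{1/2}$, the theorem follows. ∎

## References

Bass, H., Connell, E. H., and Wright, D. (1982). The Jacobian conjecture: reduction of degree and formal expansion of the inverse. *Bulletin of the American Mathematical Society* 7, 287–330.

Bean, D., Bickel, P. J., El Karoui, N., and Yu, B. (2013). Optimal M-estimation in high-dimensional regression. *Proceedings of the National Academy of Sciences* 110, 14563–14568.

Cébron, G., Dahlqvist, A., and Male, C. (2016). Universal constructions for spaces of traffics. arXiv:1601.00168.

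Chang, J., Chen, S. X., and Chen, X. (2015). High dimensional generalized empirical likelihood for moment restrictions with dependent data. *Journal of Econometrics* 185, 283–304.

Chang, W. and Kuchibhotla, A. K. (2026). Sharp debiasing for smooth functional estimation in Banach spaces. arXiv:2604.01470.

Chen, S. X., Peng, L., and Qin, Y.-L. (2009). Effects of data dimension on empirical likelihood. *Biometrika* 96, 711–722.

Cui, X., Li, R., Yang, G., and Zhou, W. (2020). Empirical likelihood test for a large-dimensional mean vector. *Biometrika* 107, 591–607.

DiCiccio, T., Hall, P., and Romano, J. (1991). Empirical likelihood is Bartlett-correctable. *Annals of Statistics* 19, 1053–1061.

El Karoui, N., Bean, D., Bickel, P. J., Lim, C., and Yu, B. (2013). On robust regression with high-dimensional predictors. *Proceedings of the National Academy of Sciences* 110, 14557–14562.

Hainmueller, J. (2012). Entropy balancing for causal effects. *Political Analysis* 20, 25–46.

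Hall, P. (1984). Central limit theorem for integrated square error of multivariate nonparametric density estimators. *Journal of Multivariate Analysis* 14, 1–16.

He, Y., Meng, B., Zeng, Z., and Xu, G. (2021). On the phase transition of Wilks' phenomenon. *Biometrika* 108, 741–748.

Hjort, N. L., McKeague, I. W., and Van Keilegom, I. (2009). Extending the scope of empirical likelihood. *Annals of Statistics* 37, 1079–1111.

Kitamura, Y. and Stutzer, M. (1997). An information-theoretic alternative to generalized method of moments estimation. *Econometrica* 65, 861–874.

Lahiri, S. N. and Mukhopadhyay, S. (2012). A penalized empirical likelihood method in high dimensions. *Annals of Statistics* 40, 2511–2540.

Lin, L., Su, F., Mou, W., Ding, P., and Wainwright, M. J. (2024). When is it worthwhile to jackknife? Breaking the quadratic barrier for Z-estimators. arXiv:2411.02909.

Liu, Y., Zou, C., and Wang, Z. (2013). Calibration of the empirical likelihood for high-dimensional data. *Annals of the Institute of Statistical Mathematics* 65, 529–550.

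Maillard, A., Foini, L., Lage Castellanos, A., Krzakala, F., Mézard, M., and Zdeborová, L. (2019). High-temperature expansions and message passing algorithms. *Journal of Statistical Mechanics*, 113301.

Newey, W. K. and Smith, R. J. (2004). Higher order properties of GMM and generalized empirical likelihood estimators. *Econometrica* 72, 219–255.

Owen, A. B. (1990). Empirical likelihood ratio confidence regions. *Annals of Statistics* 18, 90–120.

Portnoy, S. (1988). Asymptotic behavior of likelihood methods for exponential families when the number of parameters tends to infinity. *Annals of Statistics* 16, 356–366.

Sheng, Y., Sun, Y., and Huang, C.-Y. (2026). Transportable inference using target population summary statistics under covariate shift. arXiv:2603.02474.

Tropp, J. A. (2016). The expected norm of a sum of independent random matrices: an elementary approach. In *High Dimensional Probability VII*, 173–202. Birkhäuser.

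Zhang, H., Deng, L., Schiffman, M., Qin, J., and Yu, K. (2020). Generalized integration model for improved statistical inference by leveraging external summary data. *Biometrika* 107, 689–703.
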